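\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\calclayout

\newtheorem{dummy}{anything}[section]
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[dummy]{Problem}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbS}{\mathbb S}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\sT}{\mathsf T}
\newcommand{\wH}{\widetilde H}
\DeclareMathOperator{\Qd}{Qd}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}

\begin{document}

\title[Nonabelian isotropy and the smooth rank conjecture]{Group actions with nonabelian isotropy and a counterexample to the smooth rank conjecture}
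\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\"Unl\"u and Yal\c c\i n proved that a finite group acting smoothly on a manifold $M$ with abelian isotropy subgroups of rank $\leq k$ acts freely and smoothly on the product of $M$ with $k$ spheres. We extend this to a class of nonabelian isotropy subgroups, and we prove that it fails for general isotropy subgroups of rank two, even when $M$ is a point. The solvable group $\Qd(3)\times(\bbF_{257}^2\rtimes\bbF_{257}^\times)$ has rank two and has no free smooth action on any product of two spheres. This disproves the rank conjecture for smooth actions.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

By the theorem of Madsen--Thomas--Wall \cite{MTW} and earlier work of Smith and Milnor, the finite groups that act freely and smoothly on a sphere are those whose subgroups of order $p^2$ and $2p$ are cyclic for all primes $p$. The first condition says that the group has rank at most one, the \emph{rank} being the largest $k$ for which some $(\bbZ/p)^k$ is a subgroup. For products of two or more spheres no second condition has been found. The \emph{rank conjecture} predicts that, for a group of rank $k\geq2$, the least number of spheres on whose product it acts freely is $k$ (see \cite{AD,Davis}). We study this conjecture for smooth actions.

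Free smooth actions on the predicted number of spheres exist for products of two groups of rank one \cite{Hambleton}, for $p$-groups of rank two \cite{UY1}, and for $p$-groups of rank three with $p$ odd \cite{Yalcin}. If the number of spheres is not restricted, every finite group has a free, smooth, homologically trivial action \cite{UY3,Davis}. The version for finite complexes is due to Benson and Carlson \cite{BC}. It holds for the rank two groups that do not involve
$$\Qd(p)=(\bbZ/p)^2\rtimes\SL_2(p)$$
for any odd $p$ \cite{AS,Jackson}. In the opposite direction, a recent preprint of VandeBogert \cite{VandeBogert} shows that $(\bbZ/2)^k$ needs at least $k$ spheres.

\"Unl\"u and Yal\c c\i n \cite[Theorem 1.1]{UY2} proved a relative existence theorem: a smooth action on $M$ with abelian isotropy subgroups of rank $\leq k$ gives a free smooth action on the product of $M$ with $k$ spheres. Our first result weakens the hypothesis and keeps the number of spheres. For a finite group $H$, let $\Omega(H)$ be the set of its elements of square free order.

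\begin{theorem}\label{thm:positive}
Let a finite group $G$ act smoothly on a manifold $M$. Suppose that for each isotropy subgroup $H$, the set $\Omega(H)$ is a nilpotent subgroup whose order is not divisible by $p^{k+1}$ for any prime $p$. Then there is a free smooth $G$-action on $M\times\bbS^{n_1}\times\dots\times\bbS^{n_k}$ for some $n_1,\dots,n_k\geq1$.
\end{theorem}

The hypothesis holds whenever $H$ has rank $\leq k$ and its elements of prime order commute. One would like to assume nothing but the bound on the rank. Dihedral groups show that this is impossible for $k=1$, which leaves the following question.

\begin{problem}\label{prob}
Let $k\geq2$, and let $G$ act smoothly on $M$ with isotropy subgroups of rank $\leq k$. Does $G$ act freely and smoothly on the product of $M$ with $k$ spheres?
\end{problem}

When $M$ is a point, this is the existence half of the smooth rank conjecture. Our main result is that the answer is negative, already in that case.

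\begin{theorem}\label{thm:main}
Let $p$ and $r$ be odd primes such that $m=(r-1)/2$ is divisible by $p+1$, is prime to $p$, and is at least $5p(p^2-1)$. Let
$$G=\Qd(p)\times(\bbF_r^2\rtimes\bbF_r^\times),$$
where $\bbF_r^\times$ acts by scalars. Then $G$ has rank two, and $G$ does not act freely and smoothly on any closed manifold with the integral cohomology ring of $\bbS^{n_1}\times\bbS^{n_2}$, for any $n_1,n_2\geq1$.
\end{theorem}

By Dirichlet's theorem there are infinitely many such $r$ for each odd $p$. The choice $p=3$, $r=257$ gives a solvable group of order $2^{11}\cdot3^3\cdot257^2$.

The proof compares two estimates for $n_2$ in terms of $n_1\leq n_2$. The second factor of $G$ serves only to force $n_i=2d_i-1$ with $m\mid d_i$. Steenrod operations then determine the first $k$-invariant of the action of $(\bbZ/p)^2\lhd\Qd(p)$, and give $d_1=(p+1)a$. This step follows the ideas used for $A_4$ by Oliver \cite{Oliver} and R\"uping--Stephan--Yal\c c\i n \cite{RSY}. Next we apply an Adams operation to the bordism class of the orbit manifold and obtain
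$$v_p(d_2)\geq a/(p-1),$$
where $v_p$ is the $p$-adic valuation. So the second sphere is exponentially larger than the first. The estimate for the order of the bordism class is in the spirit of \cite{CF,JW}.

The opposite estimate is
$$2d_2<p^{4D+2}(2d_1+1),\qquad D=p^{v_p(a)+1}.$$
It is a quantitative form of a known obstruction. \"Unl\"u \cite{Unlu} showed that $\Qd(p)$ cannot act on a finite homotopy sphere with rank one isotropy. Okay and Yal\c c\i n \cite{OY} extended this to spherical fibrations over $B\Qd(p)$, a result also announced by Grodal, and they ruled out free actions with $n_1=n_2$. In our situation the first sphere defines a fibration only in a range of degrees. We show that a finite range is enough, using the boundedness of unstable resolutions that underlies Miller's proof of the Sullivan conjecture \cite{Miller}. When $m$ is large the two estimates contradict each other.

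The first estimate uses the tangent bundle. We do not settle the conjecture for topological actions or for finite complexes, and we do not decide whether $\Qd(p)$ itself acts freely on a product of two spheres.

Theorem \ref{thm:positive} is proved in Section \ref{sect:positive}, which is independent of the rest. Section \ref{sect:cohomology} describes the $k$-invariants, Sections \ref{sect:lower} and \ref{sect:upper} contain the two estimates, and Theorem \ref{thm:main} is deduced in Section \ref{sect:final}.

\section{Constructing actions with nonabelian isotropy}\label{sect:positive}

In this section we prove Theorem \ref{thm:positive}. We use the recursive method of \cite{UY1,UY2}, which builds on the biset construction of Park \cite{Park}. Only the choice of bisets is new. The geometric input is the following.

\begin{proposition}[{\cite[Proposition 2.1]{UY2}}]\label{prop:UY}
Let a finite group $G$ act smoothly on a finite dimensional manifold $M$. Let $\Gamma$ be a finite group with a unitary representation $\rho$, and let $\alpha_H:H\to\Gamma$ be a homomorphism for each isotropy subgroup $H$. Suppose that $\alpha_K\circ c_g$ is $\Gamma$-conjugate to $\alpha_H$ for each conjugation map $c_g:H\to K$ between isotropy subgroups. Then for some $N\geq1$ there is a smooth $G$-action on $M\times\bbS^N$, covering the action on $M$, in which $G_x$ acts on $\{x\}\times\bbS^N$ as on the unit sphere of a multiple of $\rho\circ\alpha_{G_x}$.
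\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
The hypothesis on $H$ passes to subgroups, and for $k=0$ it says that $H=1$. So it suffices to lower $k\geq1$ by one at the cost of one sphere.

Let $\Sigma=\prod_p\Sym(p^k)$, where $p$ runs over the primes dividing $|G|$. Let $H\leq G$ satisfy the hypothesis. Call $j:\Omega(H)\to\Sigma$ \emph{admissible} if, in the factor indexed by $p$, the Sylow $p$-subgroup of $\Omega(H)$ acts freely on the $p^k$ points and the other Sylow subgroups act trivially. An admissible $j$ exists and is unique up to conjugacy. Hence the $H$-$\Sigma$-biset $B_H=H\times_{\Omega(H)}\Sigma$ defined by $j$ is unique up to isomorphism. It is free as a right $\Sigma$-set.

Let $K\leq H$. The stabilizer in $K$ of the $\Sigma$-orbit of $[h,1]$ is $K\cap\Omega(H)=\Omega(K)$. It acts on this orbit through $u\mapsto j(h^{-1}uh)$, which is admissible. So $B_H$ restricts to a disjoint union of copies of $B_K$. Let $B'_H$ be the multiple of $B_H$ that has $|G|$ orbits under $\Sigma$. Then $B'_H$ restricts to $B'_K$ along every injection $K\to H$. The left actions on these bisets therefore give homomorphisms $\alpha_H$ into $\Gamma=\Sigma\wr\Sym(|G|)$ that satisfy the condition of Proposition \ref{prop:UY}.

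Let $W$ be the tensor product of the reduced permutation representations of the factors of $\Sigma$, and let $\rho$ be the natural representation of $\Gamma$ on $W^{\oplus|G|}$. On a subgroup $K$ of an isotropy subgroup, $\rho$ gives a multiple of $\Ind_{\Omega(K)}^Kj^*W$. If a Sylow subgroup of $\Omega(K)$ has order $p^k$, then it acts on $W$ by a multiple of its reduced regular representation, so $K$ fixes no nonzero vector. Thus the isotropy subgroups of $M\times\bbS^N$ satisfy the hypothesis for $k-1$.
\end{proof}

\section{Cohomology of the orbit space}\label{sect:cohomology}

In Sections \ref{sect:cohomology}--\ref{sect:upper}, $p$ is an odd prime and $X$ is a closed smooth manifold with the integral cohomology ring of $\bbS^{n_1}\times\bbS^{n_2}$, where $1\leq n_1\leq n_2$. In these sections \emph{all actions on $X$ are free, smooth, and trivial on integral cohomology}. Coefficients are in $\bbF_p$ unless stated otherwise.

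For $V\cong(\bbZ/p)^2$ write $H^*(V)=\Lambda(\mu,\nu)\otimes\bbF_p[x,y]$, with $\beta\mu=x$ and $\beta\nu=y$. A \emph{form} is a homogeneous polynomial in $x$ and $y$, and its degree is half its cohomological degree. The total Steenrod power $\cP=\sum\cP^i$ fixes $\mu$ and $\nu$, and sends a linear form $\ell$ to $\ell(1+\ell^{p-1})$. The first lemma is of a standard kind; compare \cite{RSY} for $p=2$.

\begin{lemma}\label{lem:kinv}
Let $V\cong(\bbZ/p)^2$ act on $X$. Then $n_i=2d_i-1$ for integers $d_i$, and
$$H^*(X/V)=H^*(V)/(f,g)$$
for coprime forms $f,g$ of degrees $d_1,d_2$, which are transgressions of generators of $H^*(X)$. If the action extends to a group in which $V$ is normal, then this group fixes $f$, and fixes $g$ modulo $f$.
\end{lemma}

\begin{proof}
Consider the Serre spectral sequence of $X\to X/V\to BV$. Let $s_1,s_2$ be generators of $H^*(X)$ of degrees $n_1,n_2$, and let $f$ be the transgression of $s_1$. It is the reduction of an integral class. If its degree is even, then $\beta f=0$ shows that it is a form.

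Suppose that $n_1=n_2$. This number is odd, since $p$ divides the Euler characteristic of $X$. Both generators transgress to forms $f,g$, which are not both zero because $X/V$ is finite dimensional. So the differential is injective on the top row, and $H^*(V)/(f,g)$ survives. This ring is finite, so $f$ and $g$ are coprime, and the other rows vanish.

Suppose that $n_1<n_2$. Truncating the cochain complex of $X$ at degree $n_1$ gives a triangle $K\to C^*(X)\to K'$ of complexes of $\bbF_pV$-modules. Up to a shift, $K$ is the cone of $f$. Poincar\'e duality identifies $K'$ with a shift of the dual of $K$, so $K'\cong K[-n_2]$. The Tate cohomology of $C^*(X)$ vanishes, and so that of $K$ is periodic with period $n_2+1$. In high degrees it contains $H^*(V)/(f)$, whose graded pieces therefore have bounded dimension. Hence $f$ is not nilpotent. So $n_1$ is odd and $f$ is a nonzero form.

Since $f$ is not a zero divisor, no nonzero multiple of $s_1$ is a boundary. After the differential that sends $s_1$ to $f$ and $s_1s_2$ to $fs_2$, only the rows $0$ and $n_2$ remain, and both are $H^*(V)/(f)$. The transgression of $s_2$ must have finite cokernel. So it is $g+g'\mu\nu$, where $g$ is a form prime to $f$. Its Bockstein $g'(x\nu-y\mu)$ lies in $(f)$, hence $f$ divides $g'$. This gives the stated ring. The last assertion is the naturality of transgression.
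\end{proof}

We call a linear form over $\overline{\bbF}_p$ \emph{irrational} if it is not proportional to one defined over $\bbF_p$.

\begin{lemma}\label{lem:roots}
If a nonzero form $h$ has an irrational factor of multiplicity $e>0$, and $t=v_p(e)$, then $h$ does not divide $\cP^{p^t}h$.
\end{lemma}

\begin{proof}
Extend $\cP$ linearly over $\overline{\bbF}_p$. Write $h=\ell^eh_1$ with $\ell=x+\lambda y$ and $\lambda\notin\bbF_p$. Then $\cP\ell=\ell+\ell'$, where $\ell'=x^p+\lambda y^p$ is not divisible by $\ell$. The Cartan formula gives
$$\cP^{p^t}h=(e/p^t)\,\ell^{e-p^t}(\ell')^{p^t}h_1+\ell^e\,\cP^{p^t}h_1,$$
which is not divisible by $\ell^e$.
\end{proof}

Let $\Delta=x^py-xy^p$, the product of the $p+1$ rational linear forms up to scalars. By Dickson's theorem, $\bbF_p[x,y]^{\SL_2(p)}$ is generated by $\Delta$ and a form of degree $p(p-1)$. So every nonzero invariant form is a power of $\Delta$ times an invariant form that has no rational factor and has degree divisible by $p(p-1)$.

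\begin{proposition}\label{prop:delta}
Let $\Qd(p)$ act on $X$, and let $f,g$ be the forms associated with its normal subgroup $V=(\bbZ/p)^2$. If $d_1\equiv d_2\pmod{p+1}$, then $f=\Delta^a$ up to a scalar, where $d_1=(p+1)a$.
\end{proposition}

\begin{proof}
Otherwise $f=\Delta^ah^q$, where $a\geq0$, $q\geq1$ is a power of $p$, and $h$ is an invariant form that has no rational factor and is not a $p$-th power. In particular $\deg h\geq p(p-1)$. The ideal $(f,g)$ is closed under $\cP$, and $\cP^qf\equiv\Delta^a(\cP^1h)^q$ modulo $f$. Since $g$ is prime to $\Delta^a$, there is a form $b$ with
\begin{equation}\label{eq:b}
(\cP^1h)^q\equiv bg\pmod{h^q}.
\end{equation}
By Lemma \ref{lem:roots}, $b\neq0$. Its degree is
$$\deg b=q(p-1)-a(p+1)-(d_2-d_1)\leq q(p-1).$$
Thus $\deg b\equiv\pm2\not\equiv0\pmod{p+1}$. We obtain a contradiction by showing that $b$ is a scalar times a power of $\Delta$.

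The form $g$ is prime to $h$ and invariant modulo $h^q$. By \eqref{eq:b}, $b$ is invariant modulo $h^q$. It is then invariant, because $\deg b<\deg h^q$.

Write $\cP^lg\equiv w_lg$ modulo $f$, with $w_0=1$. For $0<i<q$ the operation $\cP^i$ kills $q$-th powers. Applying it to \eqref{eq:b} and cancelling $g$, we get
$$\sum_{l=0}^iw_l\,\cP^{i-l}b\equiv0\pmod{h^q}.$$
The left side has degree less than $2q(p-1)<\deg h^q$, so it is zero. By induction, $b$ divides $\cP^ib$ for all $i<q$. Lemma \ref{lem:roots} now gives $b=\Delta^cb_0^q$, where $b_0$ is invariant and has no rational factor. Since $\deg b_0\leq p-1$, the form $b_0$ is constant.
\end{proof}

\section{A lower bound for the second dimension}\label{sect:lower}

In this section we use the tangent bundle of the orbit manifold to prove the following.

\begin{proposition}\label{prop:lower}
Let $V\cong(\bbZ/p)^2$ act on $X$ with $f=\Delta^a$, and suppose that $p+1$ divides $d_2$. Then $v_p(d_2)\geq a/(p-1)$.
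\end{proposition}

We keep these hypotheses throughout the section. Put $Y=X/V$, $d=d_1+d_2$, and $v=v_p(d_2)$. Then $Y$ is a closed oriented manifold of dimension $2d-2$. All spectra are localized at $p$.

\subsection{The tangent bundle}

\begin{lemma}\label{lem:xi}
There is a virtual complex representation $\xi$ of $V$ of dimension $d$, and a stable map $\bbS^0\to Y^{2-\xi}$ to the Thom spectrum, whose Hurewicz image corresponds to a generator of $H_{2d-2}(Y;\bbZ_{(p)})$.
\end{lemma}

\begin{proof}
Let $u,u'\in\bbF_p[x,y]/(f,g)$ be such that $u+u'\mu\nu\in H^{2i}(Y)$ has zero Bockstein. Then $xu'=yu'=0$. The socle of $\bbF_p[x,y]/(f,g)$ lies in degree $d-2$, so $u'=0$ if $i<d-1$. By Nakayama's lemma, $H^{2i}(Y;\bbZ_{(p)})$ is spanned by products of first Chern classes of characters of $V$ for $i<d-1$.

By the Atiyah--Hirzebruch filtration, $\widetilde K(Y)_{(p)}$ is therefore generated by virtual representations of dimension zero and the class coming from the top cell. The former are torsion and the latter has infinite order. So every torsion element comes from a virtual representation.

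The rational Pontryagin classes of $Y$ vanish. Below the top degree the relevant groups are zero, and in the top degree this follows from the signature theorem. Hence the reduced class of $TY\otimes\bbC$ is torsion, and one half of it comes from a virtual representation $\xi_0$ of dimension zero. Put $\xi=\xi_0+d$. Then the real virtual bundle $TY+2-\xi$ has finite order prime to $p$ in $KO(Y)$, so its $p$-local stable spherical fibration is trivial. Thus $Y^{-TY}\simeq Y^{2-\xi}$, and the Pontryagin--Thom collapse is the required map.
\end{proof}

For $H\leq V$ let $n(H)\in\bbZ$ be the virtual complex dimension of $\xi^H$.

\begin{lemma}\label{lem:borel}
We have $v_p(p\,n(V))=v$.
\end{lemma}

\begin{proof}
Let $L<V$ have order $p$. We claim that $c=n(L)-a$ is divisible by $p^{v+1}$. Choose coordinates so that $y$ restricts to zero on $L$, and put $\varphi=\mu\nu f/y\in H^*(Y)$. The annihilator of $\varphi$ in $\bbF_p[x,y]$ is $(y,g)=(y,x^{d_2})$. In particular, $\varphi x^{d_2-1}$ generates the top cohomology of $Y$.

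Let $U$ be the Thom class of $2-\xi$. The form $f/y$ has $pa$ linear factors that are nonzero on $L$. Counted with signs, $\xi$ has $d-n(L)$ characters that are nontrivial on $L$. Since $y\varphi=0$, we get
$$\cP(\varphi x^eU)=(1+x^{p-1})^{e+pa-d+n(L)}\varphi x^eU=(1+x^{p-1})^{e-d_2+c}\varphi x^eU.$$
Suppose that $c=p^tc'$ with $p\nmid c'$ and $t\leq v$. Take $e=d_2-1-p^t(p-1)$, which is nonnegative because $d_2\geq(p+1)p^v$. Then $\cP^{p^t}(\varphi x^eU)$ is $\varphi x^{d_2-1}U$ multiplied by
$$\binom{p^t(c'-p)+p^t-1}{p^t}\equiv c'\not\equiv0\pmod p.$$
This is impossible, since the top class is nonzero on $\bbS^0$ by Lemma \ref{lem:xi}. The claim follows.

A nontrivial character of $V$ is trivial on exactly one of the $p+1$ subgroups $L$. Therefore
$$p\,n(V)=\sum_Ln(L)-d\equiv(p+1)a-d=-d_2\pmod{p^{v+1}}.\qedhere$$
\end{proof}

\subsection{The bordism class}
We recall three facts. Here $[k](e)$ is the $k$-series of a formal group law, and $\langle p\rangle(e)=[p](e)/e$.

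(i) The $MU_*$-module $N=\widetilde{MU}_*(B\bbZ/p)$ is generated by the classes $z_i$ of the lens spaces of dimension $2i-1$, for $i\geq1$. The Euler class $e$ of the standard character acts by $e\cap z_i=z_{i-1}$, with $z_0=0$. The defining relations are $\langle p\rangle(e)\cap z_i=0$ \cite{CF}. By the K\"unneth sequence \cite{Landweber}, the torsion subgroup $\cT$ of $MU_{\mathrm{even}}(BV)$ is $N\otimes_{MU_*}N$, for any choice of basis of $V$.

(ii) For $k$ prime to $p$ there is a multiplicative stable operation $\Psi^k$ on $MU$. It acts on $MU_{2i}$ by $k^i$, and it sends the Euler class $e$ of a line bundle to $[k](e)/k$ \cite{Novikov}. So it multiplies the Thom class of that line bundle by $[k](e)/(ke)$.

(iii) Let $\cO$ be the ring that classifies deformations, with full level $p$ structure, of a formal group of height two over $\overline{\bbF}_p$. It is a regular local ring, and the coordinates $\hat x,\hat y$ of the two basis points generate its maximal ideal \cite[Proposition 4.3]{Drinfeld}. Over $\cO$, the series $\langle p\rangle(e)$ is a unit times $\prod(e-e_w)$, where $e_w$ runs over the coordinates of the $p^2-1$ nonzero points of the level structure. Hence $\langle p\rangle(\hat x)=\langle p\rangle(\hat y)=0$. Setting $e=0$ shows that the initial form of $p$ in $\operatorname{gr}\cO=\overline{\bbF}_p[x,y]$ is a nonzero scalar times $\Delta^{p-1}$.

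\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $s\in MU_0(BV^{2-\xi})$ be the Hurewicz image of $\bbS^0\to Y^{2-\xi}\to BV^{2-\xi}$. Let $U$ now be the Thom class in $MU$-theory, and put $z=U\cap s\in MU_{2d-2}(BV)$. The group $\pi_0(BV^{2-\xi})$ is torsion, so $z\in\cT$.

Let $k=1+p$. Then $[k](e)/e\equiv1$ modulo $\langle p\rangle(e)$. Every nontrivial character of $V$ is a coordinate for some basis. So by (i), if $e$ is its Euler class, then $[k](e)/(ke)$ acts on $\cT$ as the scalar $1/k$. Since $\Psi^ks=s$, we obtain
$$\Psi^kz=(\Psi^kU)\cap s=k^{d-n(V)}z.$$
The same calculation for a lens space gives $\Psi^kz_i=k^iz_i$. Hence $\Psi^k$ acts on $\cT_{2d-2}$ by $k^d$, and so $(k^{n(V)}-1)z=0$. By Lemma \ref{lem:borel}, $v_p(k^{n(V)}-1)=v_p(p\,n(V))=v$. Therefore
$$p^vz=0.$$

The formal group law over $\cO$ gives a ring map $MU_*\to\cO$. By (i) and (iii), there is a well defined homomorphism
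$$\cT_{2d-2}\to\cO/(\hat x^d,\hat y^d),\qquad c\,z_i\otimes z_j\mapsto c\,\hat x^{d-i}\hat y^{d-j}.$$
The associated graded ring of the target is $\overline{\bbF}_p[x,y]/(x^d,y^d)$. Write $z=\sum_{i+j\leq d}c_{ij}z_i\otimes z_j$, where $c_{ij}\in\bbZ_{(p)}$ for $i+j=d$. The image of $z$ lies in the $d$-th power of the maximal ideal. Taking the component of degree $d+(p^2-1)v$ in the equation $p^vz=0$ gives
$$\Delta^{(p-1)v}\sum_{i+j=d}c_{ij}x^{d-i}y^{d-j}=0\quad\text{in }\ \overline{\bbF}_p[x,y]/(x^d,y^d).$$
This says that $\Delta^{(p-1)v}\cap\bar z=0$, where $\bar z=\sum_{i+j=d}c_{ij}\bar z_i\otimes\bar z_j$ is the image of $z$ in mod $p$ homology.

Up to a unit, $\bar z$ is the image of the fundamental class of $Y$. The map $H_*(Y)\to H_*(BV)$ is injective by Lemma \ref{lem:kinv}. So Poincar\'e duality gives $\Delta^{(p-1)v}\in(f,g)$. A nonzero form in this ideal has degree at least $d_1=(p+1)a$, and hence $(p-1)v\geq a$.
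\end{proof}

\section{An upper bound for the second dimension}\label{sect:upper}

Let $S$ be a Sylow $p$-subgroup of $\Qd(p)$. It is extra-special of order $p^3$ and exponent $p$. Let $Z$ be its center and let $A=S/Z\cong(\bbZ/p)^2$. The $p+1$ subgroups of $S$ of order $p^2$ are elementary abelian and contain $Z$. The main result of this section is the following.

\begin{proposition}\label{prop:upper}
Let $S$ act on $X$, and suppose that $f=\Delta^a$ for some subgroup $V<S$ of order $p^2$. Put $D=p^{v_p(a)+1}$. Then
$$2d_2<p^{4D+2}(2d_1+1).$$
\end{proposition}

Put $n=2d_1+1$. For the rest of the section we assume, for a contradiction, that
\begin{equation}\label{eq:range}
p^{4D+2}n\leq2d_2.
\end{equation}
Let $X'=\bbS^1*X$ be the join with a circle on which $S$ acts trivially, with base point on the circle. Let $E=ES\times_SX'$. In degrees $\leq2d_2$ the space $X'$ has the cohomology of $\bbS^n$. So in these degrees $H^*(E)$ agrees with the free $H^*(S)$-module on $1$ and a class $U\in\wH^n_S(X')$. The restriction of $U$ to the circle is $\zeta\omega$, where $\omega$ generates $H^1(\bbS^1)$ and $\zeta\in H^{2d_1}(S)$ is the transgression of a generator of $H^{n_1}(X)$. By Lemma \ref{lem:kinv}, $\zeta$ restricts to a nonzero form on every subgroup of order $p^2$.

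\subsection{Construction of a tower}
We use the Massey--Peterson tower of $\bbS^n$ \cite{MP}; for odd primes see \cite{Barcus,HM}. Let $\Omega$ now denote the left adjoint of suspension on unstable modules over the Steenrod algebra, and let $\cU$ denote the enveloping unstable algebra. Since $n$ is odd, $H^*(\bbS^n)=\cU(\Sigma^n\bbF_p)$. Let $F_\bullet\to\Sigma^n\bbF_p$ be the minimal resolution by free unstable modules. Let $N_s$ be the image of $\Omega^sF_{s+1}\to\Omega^sF_s$, and let $K_s$ be the product of Eilenberg--MacLane spaces with $H^*(K_s)=\cU(\Omega^sF_{s+1})$.

The tower starts with $T_0=K(\bbF_p,n)$, and $T_{s+1}$ is the homotopy fiber of a map $k_s:T_s\to K_s$. The map $k_0$ realizes $F_1\to F_0$. For $s\geq1$,
$$H^*(T_s)=\cU(\Sigma^n\bbF_p\oplus N_s),$$
the map $k_s^*$ is induced by the surjection $\Omega^sF_{s+1}\to N_s$, and restriction to the fiber $\Omega K_{s-1}$ is induced by the projection onto $N_s\subseteq\Omega^sF_s$. We write $u\in H^n(T_s)$ for the fundamental class and $\sigma$ for the cohomology suspension.

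\begin{lemma}\label{lem:MP}
The space $K_s$ is a finite product of spaces $K(\bbF_p,i)$ with $n<i\leq p^{s+1}n$. Moreover:
\begin{enumerate}
\item The algebra $H^*(T_s)$ is generated by $u$ and the image of $k_s^*$.
\item The map $H^*(T_{s+1})/(u)\to H^*(\Omega K_s)$ is injective. Its image is generated, under products and Steenrod operations, by classes $\sigma(\theta)$ with $\theta\in\ker k_s^*$ of degree at most $p^{s+2}n$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (2) we take for $\theta$ the images of the generators of $\Omega^sF_{s+2}$. Everything then follows from the description above, once we know that the generators of $F_s$ have degrees $t$ with $n+s\leq t\leq p^sn$. The lower bound holds by minimality.

For the upper bound we show, for all $j\geq0$, that $\Ext^s(\Sigma^j\bbF_p,\Sigma^t\bbF_p)=0$ in unstable modules when $t>p^sj$. This is clear if $s=0$ or $j=0$. For $j\geq1$, the first derived functor of $\Omega$ takes $\Sigma^j\bbF_p$ to $\Sigma^{j'}\bbF_p$ with $j'\leq pj-1$. The algebraic EHP sequence (see \cite{Miller}) reads
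$$\Ext^s(\Sigma^{j-1}\bbF_p,\Sigma^{t-1}\bbF_p)\to\Ext^s(\Sigma^j\bbF_p,\Sigma^t\bbF_p)\to\Ext^{s-1}(\Sigma^{j'}\bbF_p,\Sigma^{t-1}\bbF_p).$$
The outer terms vanish by induction on $s$ and $j$.
\end{proof}

\begin{lemma}\label{lem:tower}
There are fibrations $E_s\to BS$ with fiber $T_s$, and maps
$$E\to E_{4D+1}\to\dots\to E_1\to E_0=BS\times K(\bbF_p,n)$$
over $BS$, such that the fundamental class of $E_0$, also written $U$, pulls back to $U$ on $E$. Let $X_s$ be the $S$-space obtained by pulling $E_s$ back to $ES$. For $Q\leq S$ and $s\leq4D$, the image of $H_Q^*(X_s)\to H_Q^*(X_{s+1})$ is the free $H^*(Q)$-module on $1$ and $U$.
\end{lemma}

\begin{proof}
We construct $E\to E_s$ inductively so that $H^*(E_s)\to H^*(T_s)$ is surjective. Suppose that this has been done for some $s\leq4D$. Lift the components of $k_s$ to $H^*(E_s)$. By \eqref{eq:range}, their pullbacks to $E$ are $H^*(S)$-combinations of $1$ and $U$. Subtracting these combinations does not change the restrictions to $T_s$, because the degrees exceed $n$. We obtain a map $\kappa:E_s\to K_s$ that extends $k_s$ and is null on $E$. Let $E_{s+1}$ be its homotopy fiber, and lift the map from $E$. The fiber of $E_{s+1}\to BS$ is $T_{s+1}$.

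Let $J$ be the ideal generated by $\kappa^*\wH^*(K_s)$. The Leray--Hirsch theorem, Lemma \ref{lem:MP}(1), and the equation $U^2=0$ give
$$H^*(E_s)=H^*(S)\{1,U\}+J.$$
The same holds over $BQ$, and $J$ vanishes on $E_{s+1}$. So the image in the statement is spanned by $1$ and $U$. Its freeness follows from Leray--Hirsch once we prove that $H^*(E_{s+1})\to H^*(T_{s+1})$ is surjective.

Let $\theta$ be as in Lemma \ref{lem:MP}(2). The class $\kappa^*\theta$ vanishes on $T_s$, so it lies in $H^{>0}(S)\{1,U\}+H^{>0}(S)J$. Pulling back to $E$ and using \eqref{eq:range}, we see that the first summand is zero. Thus $\kappa^*\theta=\sum c_i\kappa^*\theta_i$, with all $c_i$ and $\theta_i$ of positive degree.

Regard $\kappa$ as a map of pairs $(E_s,E_{s+1})\to(K_s,*)$. The relative class $\kappa^*\theta-\sum c_i\kappa^*\theta_i$ vanishes in $H^*(E_s)$, so it is the coboundary of a class in $H^*(E_{s+1})$. This class restricts to $\pm\sigma(\theta)$ on $\Omega K_s$, since the $c_i$ vanish at a point. The image of $H^*(E_{s+1})\to H^*(T_{s+1})$ is a subalgebra that contains $u$ and is closed under Steenrod operations. By Lemma \ref{lem:MP}(2), it is all of $H^*(T_{s+1})$.
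\end{proof}

\subsection{Homotopy fixed points of the center}
Let $Y_s=\Map_Z(ES,X_s)$. These spaces form a tower of $A$-spaces. The circle in $X'$ gives compatible $A$-maps $\bbS^1\to Y_s$, and hence base points.

Let $Q$ be elementary abelian with $Z\leq Q\leq S$. Let $\sT$ be the component of Lannes' functor $T_Z$ at the inclusion $Z\to Q$. We use the following properties \cite{Lannes,DS}. The functor $\sT$ is exact on unstable $H^*(Q)$-modules and commutes with suspension. It takes $H_Q^*(K)$ naturally to $H_Q^*(K^Z)$ if $K$ is a finite $Q$-complex. It takes $H_Q^*(K)$ naturally to $H_Q^*(K^{hZ})$ if $K$ is connected and has finitely many nonzero homotopy groups, all finite $p$-groups. The last case applies to $X_s$.

\begin{lemma}\label{lem:fixed}
Let $C<A$ have order $p$, and let $t$ generate $H^2(C)$. There are compatible classes $U_C\in\wH_C^{2a+1}(Y_s)$, for $1\leq s\leq4D+1$, with the following properties.
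\begin{enumerate}
\item $U_C$ restricts to $t^a\omega$ on $\bbS^1$, and $\cP U_C=(1+t^{p-1})^aU_C$.
\item The image of $\wH_C^*(Y_{s-1})\to\wH_C^*(Y_s)$ is the free $H^*(C)$-module on $U_C$.
\item The image of $\wH^*(Y_{s-1})\to\wH^*(Y_s)$ is one dimensional, and is spanned by the restriction of $U_C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be the preimage of $C$ in $S$. By Lemma \ref{lem:tower}, on $E_1$ we have $\cP U=wU$ for some $w\in H^*(S)$. Hence $\cP\zeta=w\zeta$. By Lemma \ref{lem:roots}, the nonzero form $\zeta|_Q$ is a product of rational linear forms. So it is the Euler class of a complex representation $W$ of $Q$. If $z$ generates $H^2(Z)$, then
$$w|_Z=(1+z^{p-1})^{d_1-\dim W^Z}.$$
Thus $\dim W^Z$ does not depend on $Q$. Taking $Q=V$ shows that it equals $a$.

By exactness, the image of $\wH_Q^*(Y_{s-1})\to\wH_Q^*(Y_s)$ is $\sT(H^*(Q)U)$. Restriction to $\bbS^1$ embeds $H^*(Q)U$ in $H^*(Q)\omega$ as $\zeta H^*(Q)\omega$. The inclusion $\zeta H^*(Q)\subset H^*(Q)$ is the map on reduced equivariant cohomology induced by $\bbS^0\subset\bbS^W$, where $\bbS^W$ is the one point compactification. So $\sT$ turns it into the map induced by $\bbS^0\subset\bbS^{W^Z}$. Hence restriction to $\bbS^1$ embeds $\sT(H^*(Q)U)$ as $t^aH^*(Q)\omega$. Since $Z$ acts trivially on $Y_s$, a splitting $Q\cong Z\times C$ gives natural isomorphisms $\wH_Q^*(Y_s)\cong H^*(Z)\otimes\wH_C^*(Y_s)$. This proves (1) and (2), with $U_C$ the unique class in the image that restricts to $t^a\omega$.

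Similarly, the image of $\wH_Z^*(Y_{s-1})\to\wH_Z^*(Y_s)$ is $\sT(H^*(Z)U)$. It is a quotient of $\sT(H^*(Q)U)$ by exactness. The module $H^*(Z)U=H^*(Z)\otimes_{H^*(Q)}H^*(Q)U$ is isomorphic to $\Sigma\wH_Z^*(\bbS^W)$. So $\sT(H^*(Z)U)\cong\Sigma\wH_Z^*(\bbS^{W^Z})$, which is free of rank one over $H^*(Z)$. This proves (3).
\end{proof}

\subsection{The Borel--Smith obstruction over a lens space}
Lemma \ref{lem:fixed} says that the tower $Y_s$ behaves like the join of $\bbS^1$ with a $(2a-1)$-sphere on which $A$ acts freely. No such sphere exists. The next lemma lets us reach the contradiction in a bounded number of stages.

\begin{lemma}\label{lem:algebra}
Let $a\geq1$, $D=p^{v_p(a)+1}$, and $R_D=\bbF_p[x,y]/(y^D)$. There are no elements $e,w\in R_D$, with $e$ homogeneous, such that
$$e(x,0)=x^a,\qquad\cP e=we,\qquad w(\lambda y,y)=(1+y^{p-1})^a\ \text{ for all }\lambda\in\bbF_p.$$
\end{lemma}

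\begin{proof}
We use induction on $v_p(a)$. Let $w_1$ be the component of $w$ of degree $p-1$. Since $D\geq p$, we may regard it as a form in $\bbF_p[x,y]$. It satisfies $w_1(\lambda,1)=a$ for $p$ values of $\lambda$, so $w_1=ay^{p-1}$. Setting $y=0$ in $\cP^1e=w_1e$ gives $ax^{a+p-1}=0$. Thus $p$ divides $a$, which settles the case $v_p(a)=0$.

In the remaining case $w_1=0$, so $x^p\partial_xe+y^p\partial_ye=\cP^1e=0$. Euler's identity gives $x\partial_xe+y\partial_ye=0$. Since $y^{p-1}-x^{p-1}$ is not a zero divisor, $y\partial_ye=x\partial_xe=0$. So $e$ lies in the image of the Frobenius embedding $R_{D/p}\to R_D$, and so does $we=\cP e$. The ring $R_D$ is free over this image, with a basis containing $1$, and $e$ is not a zero divisor. Hence $w$ also lies in the image. The preimages of $e$ and $w$ satisfy the same conditions for $a/p$, contrary to the inductive hypothesis.
\end{proof}

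\begin{proof}[Proof of Proposition \ref{prop:upper}]
Write $A=C\times C'$ with both factors of order $p$. Let $x$ and $y$ generate $H^2(C)$ and $H^2(C')$. Let $L=\bbS^{2D-1}/C'$ be the standard lens space, with one cell in each dimension $0,\dots,2D-1$. Put $B=BC\times L$ and $B_i=BC\times L^{(i)}$. For a space $B'$ over $BA$, let $h_s^*(B')$ be the cohomology of the associated bundle over $B'$ with fiber $Y_s$, relative to its base point section. There are isomorphisms, natural in $s$,
\begin{equation}\label{eq:cells}
h_s^*(B_i,B_{i-1})\cong\wH_C^{*-i}(Y_s).
\end{equation}
We refer to $s$ as the \emph{stage}, and use the same name for a class and its images at later stages.

First we extend $U_C\in h_1^{2a+1}(B_0)$ over $B_i$ at stage $i+1$, by induction on $i$. By \eqref{eq:cells}, the obstruction to extending from $B_{i-1}$ to $B_i$ lies in $\wH_C^{2a+2-i}(Y_i)$. For $i=1$ it vanishes, because the $p$-group $C'$ preserves the line spanned by $U_C$ and so fixes $U_C$. For $i\geq2$ its degree is less than $2a+1$, so it vanishes at the next stage by Lemma \ref{lem:fixed}(2). We obtain a class $U'\in h_{2D}^{2a+1}(B)$ extending $U_C$.

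Next we claim that every class in $h_{2D}^*(B)$ lies in $H^*(B)U'$ at stage $4D$. Suppose that a class vanishes on $B_{i-1}$ at some stage, where $B_{-1}=\emptyset$. By \eqref{eq:cells} and Lemma \ref{lem:fixed}(2), at the next stage its restriction to $B_i$ agrees with that of $c\,\varepsilon_iU'$. Here $c\in H^*(C)$, and $\varepsilon_i\in H^i(L)$ is dual to the $i$-cell. Subtracting $c\,\varepsilon_iU'$ leaves a class that vanishes on $B_i$. There are $2D$ cells, so the claim follows. In particular, at stage $4D$,
$$\cP U'=wU'\qquad\text{for some }w\in H^*(B).$$
The restriction of $U'$ to $\bbS^1$ is $e\omega$ for some $e\in H^{2a}(B)$. This class satisfies $\cP e=we$ and $e|_{BC}=x^a$.

For $\lambda\in\bbF_p$, let $C_\lambda<A$ be the subgroup of order $p$ on which $x=\lambda y$. It is the graph of a homomorphism $C'\to C$. It determines a map $L\to B$ whose composite to $BA$ factors through $BC_\lambda$. Over this copy of $L$ we have the two classes $U'$ and $U_{C_\lambda}$. Repeat the argument of the previous paragraph over $L$, using Lemma \ref{lem:fixed}(3). It shows that at stage $4D$ the class $U'|_L$ is a scalar multiple of $U_{C_\lambda}|_L$. The scalar is nonzero, since $U'$ is nonzero on a fiber. By Lemma \ref{lem:fixed}(1),
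$$\bigl(w|_L-(1+y^{p-1})^a\bigr)\,U_{C_\lambda}|_L=0.$$
Lift the first factor to $c\in H^*(C_\lambda)$. The Gysin sequence of the sphere bundle $L\to BC_\lambda$ shows that $cU_{C_\lambda}\in y^D\wH_{C_\lambda}^*(Y_{4D})$. At stage $4D+1$, Lemma \ref{lem:fixed}(2) gives $c\in(y^D)$. Thus $w|_L=(1+y^{p-1})^a$ for every $\lambda$.

The quotient of $H^*(B)$ by the ideal generated by $H^1(B)$ is $R_D$, and the quotient map commutes with $\cP$. The images of $e$ and $w$ contradict Lemma \ref{lem:algebra}. So \eqref{eq:range} is false.
\end{proof}

\section{Rank two groups without free smooth actions}\label{sect:final}

We now combine the two estimates.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $p\nmid r-1$ and $r>p+1$. So the Sylow subgroups of $G$ at $p$ and at $r$ are $S$ and $\bbF_r^2$, and both have rank two. At any other prime, a Sylow subgroup is the product of a cyclic group and a Sylow subgroup of $\SL_2(p)$, which is cyclic or generalized quaternion. Hence $G$ has rank two.

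Suppose that $G$ acts freely and smoothly on a closed manifold $X$ with the integral cohomology ring of $\bbS^{n_1}\times\bbS^{n_2}$, where $n_1\leq n_2$. We claim that every square in $G$ acts trivially on $H^*(X;\bbZ)$. This is clear if $n_1<n_2$. If $n_1=n_2$, then $n_1$ is odd, since $|G|$ divides the Euler characteristic. A nontrivial element acting on $H^{n_1}(X;\bbZ)$ by a matrix $\gamma$ has Lefschetz number $\det(1-\gamma)=0$. So $\gamma$ has finite order and eigenvalues $1$ and $\pm1$, and hence $\gamma^2=1$.

The subgroup generated by the squares contains $\Qd(p)$, which is generated by elements of order $p$. It also contains $\bbF_r^2\rtimes\langle\lambda\rangle$, where $\lambda\in\bbF_r^\times$ has order $m$. So the results of the previous sections apply to both groups.

Apply Lemma \ref{lem:kinv} at the prime $r$. It gives $n_i=2d_i-1$. The scalar $\lambda$ multiplies a form of degree $i$ by $\lambda^i$. Since it fixes $f$, and fixes $g$ modulo $f$, the number $m$ divides both $d_1$ and $d_2$. In particular, so does $p+1$.

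Now we work at the prime $p$. By Proposition \ref{prop:delta}, we may take $f=\Delta^a$ with $d_1=(p+1)a$. Put $D=p^{v_p(a)+1}$ and $t=a/(5(p-1))$, so that $d_1=5(p^2-1)t$. Since $m$ is prime to $p$, we have $d_1\geq mD/p$. Therefore
$$3\leq D\leq pd_1/m\leq t.$$
Proposition \ref{prop:lower} gives $d_2\geq mp^{5t}$, and Proposition \ref{prop:upper} gives $2d_2<p^{4t+2}(2d_1+1)$. Together they imply
$$2mp^t<p^2\bigl(10(p^2-1)t+1\bigr).$$
On the other hand, $p^{t-1}\geq t+1$ for $t\geq3$. So
$$2mp^t\geq10p^2(p^2-1)p^{t-1}\geq10p^2(p^2-1)(t+1).$$
This is a contradiction.
\end{proof}

The smooth structure was essential only in Lemma \ref{lem:xi}, where it provides the virtual representation $\xi$. For a finite complex one has only the Spivak fibration of the orbit space, and we do not know whether Proposition \ref{prop:lower} still holds. If it does, then the same groups are counterexamples to the conjecture of Benson and Carlson.

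\end{document}
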